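\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\CHb}{\overline{CH}}
\newcommand{\pa}{\partial}

\title[Higher cycles on powers of hyperelliptic curves]{Higher cycles on powers of hyperelliptic curves and Beilinson's Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a hierarchy of higher cycles on the powers of a hyperelliptic curve of genus $g$, whose first member is Collino's cycle. They span the cohomology of every fibre power of the universal curve in degrees at most $g$, which proves Beilinson's Hodge conjecture in these degrees. In a stable range they give all the higher Chow groups of the family. On a very general curve we determine the relations among them in codimension at most $g$, modulo both rational and algebraic equivalence.
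\end{abstract}

\maketitle
\addtocounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth variety defined over a number field. Beilinson's form of the Hodge conjecture (\cite{Be}, \cite{Ja}) predicts that every Hodge class in $H^{2p-n}(X,\Q(p))$ comes from the higher Chow group $CH^p(X,n)$. When $X$ is the total space of a family, it says that the monodromy invariants of Hodge type are explained by higher cycles on the fibres.

Hyperelliptic curves provide a basic example. Their Ceresa cycle vanishes, and Collino \cite{Col} found in its place an indecomposable cycle in $CH^g(JC,1)$. Colombo \cite{Co} recognized its regulator in the mixed Hodge structure on the fundamental group and computed its monodromy. The resulting classes in the first cohomology of the hyperelliptic mapping class group were studied by Luo and Watanabe \cite{LW}. There is much more cohomology than this. Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} computed, by homotopy theory, the stable cohomology of the braid groups with symplectic coefficients, and showed that it is of Tate type. Ordinary cycles account for very little of it (\cite{Ta}, \cite{CL}).

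In this paper we construct the missing cycles, and we allow all the Weierstrass points to be marked. Let $\cC\to B$ be the family $y^2=(x-e_1)\cdots(x-e_{2g+1})$. Consider the locus where the polynomial $(t-x_1)\cdots(t-x_{2m})$ is a square. To every logarithmic $n$-form $\eta$ on it we attach a cycle
$$Z(\eta)\in CH^{m+n}(\cC^{2m},n).$$
Collino's cycle is the case $m=n=1$. We prove three results (Th.~\ref{family} and Th.~\ref{fibre}).
\begin{enumerate}
\item For every $k$ these cycles, with the evident divisors, generate $H^i(\cC^k,\Q)$ for $i\le g$. So Beilinson's Hodge conjecture holds in these degrees.
\item If $g$ is large compared with $k$, the codimension and the number of marked Weierstrass points, they also generate the higher Chow groups of $\cC^k$ over those of the ground field.
\item On a very general curve, and for $m+n\le g$, the form $\eta$ can be recovered from $Z(\eta)$. Modulo algebraic equivalence and decomposable cycles, exactly the restriction of $\eta$ to the fibre survives.
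\end{enumerate}
The restrictions in (3) form a space $L^n_m$, whose dimension is given by
$$\sum_{m,n}\dim L^n_m\; t^n\,\frac{u^{2m}}{(2m)!}=\cos(\sqrt t\,u)^{-(2g+1+1/t)}.$$
In particular we determine, in every genus, the ring generated on a very general hyperelliptic jacobian by the theta divisor and the Collino classes, modulo the same equivalence (Th.~\ref{jac}).

The idea behind (1) and (2) comes from analytic number theory, where the main term in an average of quadratic characters is due to the squares (see for instance \cite{AK}). The proof of (3) uses Mumford's induced differentials \cite{Mu} and Schiffer variations, in the spirit of \cite{CP} and \cite{Col}. That such invariants can detect algebraic equivalence is an idea of Voisin \cite{Vo}.

In section 1 we study logarithmic forms on the locus of squares. In section 2 we construct the cycles and state the main results. Section 3 contains the proof of (1) and (2), and section 4 that of (3). Section 5 treats the jacobian. In section 6 we return to the fundamental group and say what remains open.

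\section{Logarithmic forms on the locus of squares}

All cohomology groups and higher Chow groups have rational coefficients. We use freely the localization sequence and the homotopy invariance of higher Chow groups \cite{Bl}.

\subsection{Configuration spaces}
Let $\Conf_M$ be the space of $M$ distinct ordered points $z_i$ on the affine line. Let $\cA(\Conf_M)$ be the graded $\Q$-algebra of forms generated by the $d\log(z_i-z_j)$. By Arnold \cite{Ar} it is isomorphic to the cohomology ring, and it is defined by the three-term relations.

Fix $g\ge2$ and put
$$N=2g+1,\qquad B=\Conf_N,\qquad f(x)=(x-e_1)\cdots(x-e_N).$$
The algebra $\cA(\Conf_{N+l})$ is a free $\cA(B)$-module. Its quotient by the ideal generated by $\cA^{>0}(B)$ is the algebra of restrictions of these forms to a fibre of $\Conf_{N+l}\to B$, and this is the cohomology of the fibre \cite{Br}.

\subsection{The locus of squares}
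Let
$$X_k=\{(e,x)\in B\times\mathbf A^k:\ f(x_j)\ne0\text{ for all }j\}.$$
Let $\Sigma_m\subset X_{2m}$ be the closed subset where $\prod_j(t-x_j)=Q(t)^2$ for a monic polynomial $Q$. The first $m$ coefficients of $Q^2$ determine those of $Q$ polynomially. So the coefficients of $Q$ are regular functions on $\Sigma_m$, and $\Sigma_m$ is cut out by $m$ equations.

Coincidences among the $x_j$ stratify $\Sigma_m$. The strata are indexed by the partitions of $\{1,\dots,2m\}$ into blocks of even size, and a stratum with $l$ blocks is a copy of $\Conf_{N+l}$. Let $S_l$ be the disjoint union of the strata with $l$ blocks. The components of the dense open set $S_m$ correspond to the perfect matchings. Taking residues along the divisors where two blocks collide gives a complex
\begin{equation}\label{res}
\cA^n(S_m)\longrightarrow\cA^{n-1}(S_{m-1})\longrightarrow\cdots\longrightarrow\cA^{n-m+1}(S_1)\longrightarrow0 .
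\end{equation}
It is a row of the spectral sequence of the stratification in Borel--Moore homology.

Let $R^n_m$ be the kernel of the first map. We call its elements {\it logarithmic $n$-forms on $\Sigma_m$}. Let $L^n_m$ be the kernel of the first map in the complex of restrictions to a fibre over $B$. For $m=0$ we put $\Sigma_0=B$, $R_0=\cA(B)$ and $L_0=\Q$.

\begin{prop}\label{exact}
The complex \eqref{res} and its restriction to a fibre are exact except at the first term. The $\cA(B)$-module $R_m=\bigoplus_nR^n_m$ is free, and $R_m/\cA^{>0}(B)R_m=L_m$.
\end{prop}

\begin{proof}
We begin with the fibre. Put $U=\C-\{e_1,\dots,e_N\}$, and let $\Sigma\subset U^{2m}$ and $S'_l$ be the fibres of $\Sigma_m$ and $S_l$. The set $\Sigma$ has dimension $m$ and is cut out by $m$ equations, so $\Q_\Sigma[m]$ is perverse (\cite{Di}, 5.1). The inclusions $j_l$ of the $S'_l$ are affine, so the $P_l=j_{l!}\Q[l]$ are perverse as well (\cite{BBD}, 4.1). The sheaf $\Q_\Sigma$ is filtered with quotients $P_l[-l]$. Taking perverse cohomology we get an exact sequence of mixed Hodge modules \cite{Sa}
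\begin{equation}\label{perv}
0\to P_1\to\cdots\to P_m\to\Q_\Sigma[m]\to0 .
\end{equation}

The closure of a stratum is a power $U^c$, and $\Q_{U^c}[c]$ is simple. By inclusion and exclusion, the class of $P_l$ in the Grothendieck group is a combination of these objects. So they are its only composition factors, with no Tate twist. Since $H^1_c(U)$ has weight $0$ and $H^2_c(U)$ has weight $2$, the group
$$\mathbf H^i_c(\Q_{U^c}[c])=H^{c+i}_c(U^c)$$
is pure of weight $2i$. Therefore $\mathbf H^i_c$ is pure of weight $2i$ on every subquotient of the $P_l$. All connecting homomorphisms between such objects then vanish, and $\mathbf H_c^i$ carries \eqref{perv} to an exact sequence
$$0\to H_c^{1+i}(S'_1)\to\cdots\to H_c^{m+i}(S'_m)\to H_c^{m+i}(\Sigma)\to0 .$$
For $i=m-n$ its Poincar\'e dual is the assertion about the fibre.

The sum over $n$ of the complexes \eqref{res} is a finite complex of graded free $\cA(B)$-modules, and we have just treated its reduction modulo $\cA^{>0}(B)$. By Nakayama's lemma its last map is surjective. So this map splits, and its kernel is free and commutes with the reduction. Continuing from right to left gives the remaining statements.
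\end{proof}

\begin{cor}
$\displaystyle\sum_{m,n}\dim L^n_m\,t^n\frac{u^{2m}}{(2m)!}=\cos(\sqrt t\,u)^{-N-1/t}$.
\end{cor}

\begin{proof}
Put $\beta=-N-1/t$. The fibre of a stratum with $l$ blocks has Poincar\'e polynomial
$$\prod_{j=0}^{l-1}\bigl(1+(N+j)t\bigr)=(-t)^l\,l!\binom{\beta}{l}.$$
By Prop.~\ref{exact} it contributes to $\sum_n\dim L^n_mt^n$ with the factor $(-t)^{m-l}$. The partitions into $l$ even blocks have exponential generating function $(\cosh u-1)^l/l!$. So the sum equals $\sum_l\binom{\beta}{l}(\cosh(\sqrt{-t}\,u)-1)^l$.
\end{proof}

For $m=1$ and $m=2$ the polynomial $\sum_n\dim L^n_mt^n$ is $1+Nt$ and $(1+Nt)(3+(3N+2)t)$ respectively.

\section{The higher cycles}

\subsection{From forms to cycles}

\begin{lem}\label{chow}
Over any field $F$ of characteristic zero
$$CH^p(\Sigma_m,n)=\bigoplus_sR^s_m\otimes CH^{p-s}(F,n-s).$$
The cycle class maps $R^n_m$ isomorphically onto $H^{BM}_{2(N+m)-n}(\Sigma_m(\C))$.
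\end{lem}

\begin{proof}
The symbols $\{z_i-z_j\}\in CH^1(\Conf_M,1)$ satisfy the three-term relations, by the Steinberg relation. So there is a ring homomorphism
$$\cA(\Conf_M)\otimes CH^*(F,*)\longrightarrow CH^*(\Conf_M,*).$$
The space $\Conf_{M+1}$ is the complement of $M$ disjoint sections in the affine line over $\Conf_M$. By localization, its higher Chow ring is free over that of $\Conf_M$ on $1$ and the $\{z_{M+1}-z_i\}$. The same holds for $\cA$, so the homomorphism is bijective by induction.

A nonzero monomial in the symbols contains a given $\{z_i-z_j\}$ at most once, and its other factors extend over the stratum where only $z_i$ and $z_j$ collide. So the boundary map to this stratum is the residue tensored with the identity. Hence the first page of the localization spectral sequence of $\Sigma_m$ is \eqref{res} tensored with $CH^*(F,*)$. By Prop.~\ref{exact} the second page is concentrated on $S_m$, which gives the first statement. The same argument applies to Borel--Moore homology, and on $S_m$ the class of a symbol is its logarithmic form.
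\end{proof}

\subsection{The odd part}\label{odd}
Let $\cC\to B$ be the smooth projective family of curves $y^2=f(x)$. Let $V$ be its local system $H^1$ and $\cC^k$ its $k$-th fibre power. The $k$ hyperelliptic involutions act on $\cC^k$. A superscript $-$ denotes the {\it odd part}, where each of them acts by $-1$. Thus
$$H^{k+n}(\cC^k)^-=H^n(B,V^{\otimes k}),$$
which is a cohomology group of the pure braid group. Every other eigenspace is the odd part for a product $\cC^j\times(\mathbf P^1)^{k-j}$. So by the projective bundle formula it is enough to study odd parts.

Let $\tilde X_k\subset\cC^k$ be the preimage of $X_k$. Its complement is a union of invariant strata, on each of which some involution acts trivially. Hence restriction to $\tilde X_k$ is an isomorphism on the odd parts of cohomology and of higher Chow groups. These are in turn the anti-invariant parts for the \'etale double cover of $X_k$ given by
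$$w^2=f(x_1)\cdots f(x_k),\qquad w=y_1\cdots y_k .$$
For a variety $S$ with an \'etale double cover we denote the anti-invariant parts by $H^i(S,\chi)$ and $CH^p(S,\chi,n)$.

Over $\Sigma_m$ the cover splits, because $\prod_jf(x_j)$ is the square of the resultant $\mathrm{Res}(Q,f)$. Let $\eta\in R^n_m$, viewed as a class in $CH^n(\Sigma_m,n)$ over $\Q$. We pull it back to the preimage of $\Sigma_m$ in $\tilde X_{2m}$, multiply it by the locally constant sign $w/\mathrm{Res}(Q,f)$, and push it forward. This defines
$$Z(\eta)\in CH^{m+n}(\tilde X_{2m},n)^-=CH^{m+n}(\cC^{2m},n)^- .$$
The map $Z$ is linear over $\cA(B)$. It commutes with permutations of the factors and with exterior products over $B$.

\subsection{Examples}\label{ex}
For $m=1$ we have $\Sigma_1=\Conf_{N+1}$. Let $\Delta$ be the diagonal of a fibre $C\times C$ and $\Delta'$ the graph of the involution. For $h=(x-e_1)/(x-e_2)$ we get
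$$Z(1)=\Delta-\Delta',\qquad Z(d\log h)=(\Delta,h)-(\Delta',h).$$
The sum map $C\times C\to JC$, based at a Weierstrass point, contracts $\Delta'$. It takes $2Z(d\log h)$ to the image of Collino's cycle under multiplication by $2$.

For $m=2$ take $d\log(x_1-x_3)$ on the component $(12)(34)$, take $-d\log(x_1-x_2)$ on $(13)(24)$, and take zero on $(14)(23)$. The residues on the small diagonal cancel. We obtain a cycle in $CH^3(C^4,1)$ which does not depend on the ordering of the $e_i$.

\subsection{Main results}

\begin{thm}\label{family}
{\rm(1)} If $2m+n\le g$, the class of $Z(\eta)$ defines an isomorphism
$$R^n_m\ \simeq\ H^n(B,V^{\otimes 2m}).$$
For every $k$ and every $i\le g$ the group $H^i(\cC^k,\Q)$ is a direct sum of Tate Hodge structures, and the cycle class map
$$CH^p(\cC^k,2p-i)\longrightarrow Hom_{MHS}(\Q,H^i(\cC^k,\Q(p)))$$
is surjective for all $p$, already on the cycles defined over $\Q$.

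{\rm(2)} Let $G$ be the group of permutations of $e_{r+1},\dots,e_N$, and suppose $2p+k+2r\le2g+1$. Over any field $F$ of characteristic zero, the $G$-invariant part of $CH^p(\cC^k,n)^-$ is zero if $k$ is odd. If $k=2m$, the map $Z$ identifies it with
$$\bigoplus_s\,(R^s_m)^G\otimes CH^{p-m-s}(F,n-s).$$
\end{thm}

The $G$-invariants in (2) are the higher Chow groups of the family over $B/G$, in which only $r$ of the roots are marked.

Let $Y$ be a smooth projective complex variety. We define $\CHb^p(Y,n)$ as the quotient of $CH^p(Y,n)$ by the span of two kinds of cycles:
\begin{itemize}
\item the {\it algebraically trivial} ones $z_t-z_{t'}$, where $z\in CH^p(Y\times T,n)$ and $T$ is a smooth connected curve, not necessarily complete;
\item the {\it decomposable} ones $a\cdot z$, where $a\in CH^q(\C,j)$ with $j>0$ and $z\in CH^{p-q}(Y,n-j)$.
\end{itemize}
For $n=0$ this is the group of cycles modulo algebraic equivalence. We call a fibre $C$ of $\cC$ {\it very general} if $e_1,\dots,e_N$ are algebraically independent over $\Q$.

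\begin{thm}\label{fibre}
Let $C$ be very general and let $m+n\le g$. Then the map $Z:R^n_m\to CH^{m+n}(C^{2m},n)$ is injective, and it induces an injection
$$L^n_m\hookrightarrow\CHb^{m+n}(C^{2m},n).$$
\end{thm}

We shall see in section 5 that the second map is never injective when $n\le m$ and $m+n>g$.

\section{The complement of the squares and proof of \ref{family}}

Let $X'_k\subset X_k$ be the open set where $\prod_j(t-x_j)$ is not a square. It is all of $X_k$ if $k$ is odd. We show that it contributes nothing in the range of the theorem. The method is to fix the points $x_j$ and let the branch points move.

\subsection{Cohomology}

\begin{lem}\label{van1}
$H^i(X'_k,\chi)=0$ for $i\le g$.
\end{lem}

\begin{proof}
A nonempty fibre of $X'_k\to\mathbf A^k$ is the configuration space $\Conf_N(U)$ of $U=\C-\{x_1,\dots,x_k\}$. On it $\chi$ is the restriction of $\lambda^{\boxtimes N}$, where $\lambda$ is the rank one local system on $U$ defined by the square root of $\prod_j(x_j-t)$. By the definition of $X'_k$, $\lambda$ is not trivial.

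Consider the Leray spectral sequence of $j:\Conf_N(U)\to U^N$. The sheaf $R^qj_*\Q$ is a direct sum of constant sheaves on the diagonals of codimension $q$ \cite{To}. Such a diagonal is a product of copies of $U$, one for each block of a partition of $\{1,\dots,N\}$. A block of size $a$ contributes $a-1$ to $q$. It carries the local system $\lambda^a$, which has no $H^0$ if $a$ is odd. For either parity of $a$ the block thus contributes at least $a/2$ to the total degree. Hence the cohomology of the fibre vanishes in degrees below $N/2$, that is, in degrees at most $g$.

By Poincar\'e duality the compactly supported cohomology of every fibre vanishes in degrees at least $2N-g$. So that of $X'_k$ vanishes in degrees at least $2N+2k-g$. We conclude by duality on $X'_k$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{family}(1)]
Let $i\le g$. By the lemma and \ref{odd}, the group $H^i(\cC^k)^-$ vanishes for $k$ odd. For $k=2m$ the Gysin map
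$$H^{BM}_{2(N+k)-i}(\Sigma_m)\longrightarrow H^i(X_k,\chi)=H^i(\cC^k)^-$$
is an isomorphism. By Lemma \ref{chow} its source is $R_m^{i-2m}$, and it takes $\eta$ to the class of $Z(\eta)$.

By \ref{odd} it follows that all of $H^i(\cC^k)$ is spanned by classes of higher cycles defined over $\Q$. A class coming from codimension $p$ spans a Hodge substructure of type $(p,p)$. So $H^i(\cC^k)$ is the direct sum over $p$ of the images of the cycle class maps, which proves the remaining assertions.
\end{proof}

\subsection{Higher Chow groups}
We use the following consequence of localization. Let $S\to T$ be a flat morphism of equidimensional varieties. If $CH^q(S_t,\chi,*)=0$ for all $q\le p$ and all geometric points $t$ of $T$, then $CH^q(S,\chi,*)=0$ for all $q\le p$. Indeed, with rational coefficients the groups of the fibre over any point of $T$ inject into those of the geometric fibre, and one argues by noetherian induction on $T$.

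Let $K$ be an algebraically closed field of characteristic zero, $E\subset K$ a finite set, and $E_0\subset E$ a nonempty subset. Let $\cP_M$ be the variety of monic polynomials $u$ of degree $M$ with no zero in $E$, and let $\cP_M^\circ$ be the open set of squarefree ones. We equip them with the double cover $w^2=\prod_{x\in E_0}u(x)$. The next lemma is the squarefree sieve, in the geometric form used in \cite{VW}.

\begin{lem}\label{van2}
$CH^p(\cP^\circ_M,\chi,*)=0$ if $2p\le M-|E|$.
\end{lem}

\begin{proof}
We may assume $p\ge0$, so that $M\ge|E|$. Evaluation on $E$ then makes $\cP_M$ an affine bundle over the torus $\mathbf G_m^E$, and the double cover comes from an isogeny of split tori. Its involution is a translation by a point of order two. This acts trivially on the rational higher Chow groups of a split torus, which are generated over those of $K$ by the symbols of the coordinates. So $CH^*(\cP_M,\chi,*)=0$.

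Every $u$ can be written uniquely as $u_0v^2$ with $u_0,v$ monic and $u_0$ squarefree. The locus where $\deg v=j$ has codimension $j$. The map from $\cP^\circ_{M-2j}\times\cP_j$ to it is finite and bijective, so it identifies their higher Chow groups. The double cover pulls back to that of the first factor. For $j\ge1$ these groups vanish in codimension at most $p-j$, by induction on $M$ and the remark above. The localization sequence gives the result.
\end{proof}

\begin{proof}[Proof of Th.~\ref{family}(2)]
Project $X'_k/G$ to the coordinates $x_1,\dots,x_k$, $e_1,\dots,e_r$. A nonempty geometric fibre is $\cP^\circ_{N-r}$, where $E$ is the set of values of these coordinates and $E_0$ is the set of values taken an odd number of times by the $x_j$. Since $|E|\le k+r$, Lemma \ref{van2} gives $CH^p(X'_k/G,\chi,*)=0$. This settles the case of odd $k$. For $k=2m$, localization shows that
$$CH^{p-m}(\Sigma_m,n)^G\longrightarrow CH^p(X_k,\chi,n)^G$$
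is bijective, and we apply Lemma \ref{chow}.
\end{proof}

\section{The infinitesimal invariant and proof of \ref{fibre}}

Any given relation among cycles over $\C$ is defined over an algebraically closed subfield $K$ of finite transcendence degree $\delta$. We work over such a field, containing the $e_i$. In this section all differential forms are absolute, that is, relative to $\Q$.

\subsection{Cycles act on forms}
Let $Y$ be smooth and projective of dimension $m$ over $K$, and let $\omega$ be a regular $j$-form on $Y$. Let $W$ be a smooth connected variety with function field $L$. By \cite{NS} and localization, $CH^{m+n}(Y_L,n)$ is generated by the pairs $(P,u)$, where $P$ is a closed point of $Y_L$ and $u\in K^M_n(L(P))$. The relations are given by the tame symbols on curves. If $z\in CH^{m+n}(Y\times W,n)$ restricts to $\sum(P,u)$, we put
\begin{equation}\label{act}
z^*\omega=\sum\mathrm{Tr}_{L(P)/L}\,(d\log u\wedge P^*\omega)\ \in\ \Omega_L^{j+n}.
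\end{equation}
This is well defined by the residue theorem on curves over $L$.

\begin{lem}\label{forms}
The form $z^*\omega$ is regular on $W$, and its formation commutes with restriction to a smooth divisor. If $W$ is the complement of a smooth divisor in a smooth variety, $z^*\omega$ has at most a logarithmic pole along it.
\end{lem}

\begin{proof}
Let $v$ be a divisorial valuation of $L$. As $Y$ is proper, $P^*\omega$ is regular at the places of $L(P)$ over $v$. So $d\log u\wedge P^*\omega$ has logarithmic poles there, with residues given by the tame symbols of $u$. The trace preserves logarithmic forms and commutes with residues. Hence $z^*\omega$ is logarithmic at $v$, with residue $(\pa_vz)^*\omega$. If $v$ is a divisor of $W$, then $\pa_vz=0$. Finally, the restriction of $z$ to a divisor with local equation $t$ is $\pa_v(\{t\}\cdot z)$.
\end{proof}

\subsection{The invariant}
From now on $Y=C^m$ and $m+n\le g$. Choose distinct rational numbers $b_1,\dots,b_n$, and distinct rational numbers $c_1,\dots,c_m$. The two sets are allowed to meet.

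Since the $e_j$ are algebraically independent, there are derivations $\pa_i$ of $K$ with
$$\pa_i(e_j)=\frac1{e_j-b_i}.$$
They are linearly independent, by Cauchy's determinant. Extend $\pa_i$ to the function field of $\mathbf P^1$ by $x\mapsto1/(x-b_i)$. This derivation is regular away from $b_i$, and it is tangent to the divisors $x=e_j$ and $x=\infty$. So it lifts to a derivation of $C$, regular except for simple poles over $b_i$. Letting it act on all the factors we get a derivation $D_i$ of $Y$. It has simple poles along the divisors $x_a=b_i$, and it commutes with the involutions and with the permutations of the factors.

Choose a basis $\kappa_1,\dots,\kappa_\delta$ of $\Omega^1_K$ such that $\kappa_j(\pa_i)$ is $1$ for $j=i$ and $0$ otherwise. Put
$$\Omega=\frac{dx_1}{y_1}\wedge\cdots\wedge\frac{dx_m}{y_m}\wedge\kappa_1\wedge\cdots\wedge\kappa_\delta .$$
The regular forms of top degree on $Y$ are the $\Psi\Omega$, where $\Psi$ is a polynomial of degree less than $g$ in each $x_a$. Set
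$$\ell_a(x)=\prod_{a'\ne a}(x-c_{a'}),\qquad \tilde D_i=\prod_{a=1}^m(x_a-b_i)\cdot D_i,$$
$$\omega=\prod_{a=1}^m\ell_a(x_a)\cdot\iota_{\tilde D_n}\cdots\iota_{\tilde D_1}\Omega ,$$
where $\iota$ denotes contraction.

The form $\omega$ is regular on $Y$. Indeed it is the contraction with $D_1,\dots,D_n$ of a form $\Psi\Omega$, in which $\Psi$ has degree $m+n-1<g$ in each variable and vanishes on the polar divisors of the $D_i$. These divisors are distinct for distinct $i$. Notice also that $\kappa_j\wedge\omega=0$ for $j>n$.

For $z\in CH^{m+n}(Y\times Y,n)$ the form $z^*\omega$ is regular of top degree. We write $z^*\omega=\Psi_z\Omega$ and define
$$I(z)=\Psi_z(c_1,\dots,c_m)\in K .$$

Let $\eta\in R^n_m$. For a permutation $\sigma$ of $\{1,\dots,m\}$, let $\eta_\sigma$ be the component of $\eta$ on the matching that pairs $a$ with $m+\sigma(a)$. We view it as a form in the $e_j$ and in the coordinates $x_1,\dots,x_m$ of the second factor $Y$.

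\begin{prop}\label{value}
Up to a nonzero factor, $I(Z(\eta))$ is the value of $\eta_{id}(\tilde D_1,\dots,\tilde D_n)$ at $x=c$.
\end{prop}

\begin{proof}
The only components of $\Sigma_m$ that dominate the second factor are those just described. Over its generic point, the one indexed by $\sigma$ gives $2^m$ rational points, permuted by the involutions. Both $Z(\eta)$ and $\omega$ are odd, so these points contribute equally to \eqref{act}. We have
$$\eta_\sigma\wedge\iota_{\tilde D_n}\cdots\iota_{\tilde D_1}\Omega=\eta_\sigma(\tilde D_1,\dots,\tilde D_n)\,\Omega,$$
and therefore
$$\Psi_{Z(\eta)}=2^m\sum_\sigma\mathrm{sgn}(\sigma)\,\eta_\sigma(\tilde D_1,\dots,\tilde D_n)\prod_a\ell_a(x_{\sigma(a)}).$$
The $\eta_\sigma$ and the $\tilde D_i$ are regular at $x=c$. The last product vanishes there exactly when $\sigma$ is not the identity.
\end{proof}

\subsection{Algebraic equivalence}

\begin{prop}\label{alg}
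Suppose $n\le m$ and $b_i=c_i$ for $i\le n$. Then $I$ vanishes on algebraically trivial cycles and on decomposable cycles.
\end{prop}

\begin{proof}
Let $z\in CH^{m+n}(Y\times Y\times T,n)$, where $T$ is a smooth connected curve with smooth completion $\bar T$. Near a point of $\bar T$ choose a local parameter $t$. Put $\tau=dt$ if the point lies in $T$, and $\tau=dt/t$ otherwise.

The degree of $z^*\omega$ is one less than the top degree on $Y\times T$. So
$$z^*\omega=\iota_\Xi(\tau\wedge\Omega)$$
for a rational derivation $\Xi$. Put $\Psi_0=\tau(\Xi)$ and $\Psi_i=\kappa_i(\Xi)$. By Lemma \ref{forms} these are polynomials in the $x_a$, of degree less than $g$ in each, with coefficients regular near the chosen point of $\bar T$. For $i>n$ we have $\kappa_i\wedge z^*\omega=0$, hence $\Psi_i=0$.

We claim that for $1\le i\le n$ the polynomial $\Psi_i$ vanishes on every divisor $x_a=b_i$. Extend the $D_i$ by $D_i(t)=0$, and let $\pa_\tau$ be the $K$-linear vector field on $T$ dual to $\tau$. Then $\Xi-\Psi_0\pa_\tau-\sum_i\Psi_iD_i$ is tangent to the fibres of $Y\times T\to T$. Contracting it with $dx_a/y_a$ gives
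$$\phi=\frac1{y_a}\Bigl(\Xi(x_a)-\sum_{i=1}^n\frac{\Psi_i}{x_a-b_i}\Bigr).$$
Regard $\phi$ as a function on the $a$-th copy of $C$, over the function field of the other factors. The form $z^*\omega$ is regular on this curve, and $D_i$ has poles only over $b_i$. So $\phi$ is regular except for simple poles over the $b_i$, where its polar parts come from the second term. These polar parts are odd under the involution.

The odd part of $\phi$ therefore has the same polar parts, and it is of the form $y_a\rho(x_a)/\prod_i(x_a-b_i)$ with $\rho$ a polynomial. At infinity $y_a$ has a pole of order $2g+1$, while the denominator has a pole of order $2n\le2g$. Hence $\rho=0$. The polar parts vanish, which proves the claim.

Since $c_i=b_i$, the claim gives $\Psi_i(c)=0$ for $i\ge1$. Now restrict to a nearby point $t_0\in T(K)$. The form $\tau$ restricts to some $\tau_0\in\Omega^1_K$, and by Lemma \ref{forms}
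$$\Psi_{z_{t_0}}=\Bigl(\Psi_0-\sum_{i=1}^n\tau_0(\pa_i)\Psi_i\Bigr)\Big|_{t_0}.$$
So $I(z_{t_0})$ is the value of $\Psi_0(c)$ at $t_0$. Thus $t_0\mapsto I(z_{t_0})$ extends to a regular function on the complete curve $\bar T$, and it is constant.

It remains to consider $a\cdot z'$ with $a\in CH^q(K,j)$ and $j>0$. If $q>j$ then $a=0$. If $q=j$ then $a$ is a sum of Milnor symbols, so $a\cdot z'$ is algebraically trivial, with $T=\mathbf G_m$. If $q<j$ then $z'$ restricts to zero over the generic point of the second factor, because $CH^{m+n-q}(Y_L,n-j)=0$ for dimension reasons.
\end{proof}

\begin{proof}[Proof of Th.~\ref{fibre}]
Let $0\ne\eta\in R^n_m$. After permuting the $2m$ factors we may assume $\eta_{id}\ne0$. Since the $e_j$ are algebraically independent, we can choose $c$ so that $\eta_{id}$ does not vanish at the point $(e,c)$ of $\Conf_{N+m}$. At this point $D_i$ is the tangent vector with coordinates $1/(e_j-b_i)$ and $1/(c_a-b_i)$. As $b_i$ runs through the rational numbers other than the $c_a$, these vectors span the tangent space. So we can choose the $b_i$ with $\eta_{id}(\tilde D_1,\dots,\tilde D_n)\ne0$ at $c$. By Prop.~\ref{value}, $Z(\eta)\ne0$.

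The elements of $\cA^{>0}(B)R_m$ give decomposable cycles on the fibre. So by Prop.~\ref{exact} the map to $\CHb$ factors through $L^n_m$. Suppose that the image of $\eta$ in $L^n_m$ is not zero. Then $n\le m$, and after permuting the factors we may assume that the coefficient of $dx_1\wedge\cdots\wedge dx_n$ in $\eta_{id}$ is not zero. Choose $c$ where it does not vanish, and take $b_i=c_i$. At $x=c$ the derivation $\tilde D_i$ is now a nonzero multiple of $\pa/\pa x_i$. By Prop.~\ref{value} we have $I(Z(\eta))\ne0$, and by Prop.~\ref{alg} the class of $Z(\eta)$ in $\CHb$ is not zero.
\end{proof}

\section{The tautological ring of the jacobian}

Let $M=h^1(C)$ be the odd part of the motive of $C$. The motive of $JC$ is the symmetric algebra of $M$ \cite{Ku}. So $CH^*(JC,*)$ is the sum over $k$ of the symmetric parts of the groups $CH^*(C^k,*)^-$, with the symmetrized exterior product. The same holds for $\CHb$. Let
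$$\theta\in CH^1(JC),\qquad\xi_i\in CH^2(JC,1)\quad(1\le i\le N)$$
correspond to $Z(1)$ and to $Z(d\log(x-e_i))$. Then $\theta$ is a nonzero multiple of the symmetric theta divisor, and by \ref{ex} the $\xi_i$ are the Collino cycles, seen in codimension two. They anticommute. For $S\subset\{1,\dots,N\}$ let $\xi_S$ be the product of the $\xi_i$ with $i\in S$, in increasing order.

The tautological ring of ordinary cycles on a hyperelliptic jacobian, modulo algebraic equivalence, is $\Q[\theta]/(\theta^{g+1})$ (\cite{CvG}, \cite{Bea}). The dimension of its analogue for higher cycles grows exponentially with $g$:

\begin{thm}\label{jac}
Let $C$ be very general. The subring of $\CHb^*(JC,*)$ generated by $\theta$ and the $\xi_i$ has as a basis the monomials $\theta^j\xi_S$ with $j+2|S|\le g$. All other monomials vanish in it.
\end{thm}

\begin{proof}
Put $n=|S|$ and $m=n+j$. Monomials with different $(m,n)$ lie in different groups. The monomial $\theta^j\xi_S$ is a nonzero multiple of $Z(\eta)$, where on each component $\eta$ is the symmetrization in $x_1,\dots,x_m$ of
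$$d\log(x_1-e_{i_1})\wedge\cdots\wedge d\log(x_n-e_{i_n}),\qquad S=\{i_1,\dots,i_n\}.$$
Taking iterated residues along $x_1=e_{i_1},\dots,x_n=e_{i_n}$ shows that these forms are independent in $L^n_m$. For $j+2n\le g$ the independence of the monomials follows from Th.~\ref{fibre}.

For the relations, let $\Lambda:\mathrm{Sym}^kM\to\mathrm{Sym}^{k-2}M(-1)$ be the sum of the contractions of two factors by the intersection form. As $M$ has categorical dimension $-2g$, we can normalize $\Lambda$ so that $\Lambda\theta-\theta\Lambda=g-k$ on $\mathrm{Sym}^kM$.

Each term of $\Lambda\xi_S$ has a factor of one of two kinds. The first is the contraction of a single $\xi_i$, which lies in $CH^1(\C,1)$. The second is the composition of the correspondences $Z(d\log(x-e_i))$ and $Z(d\log(x-e_{i'}))$. Restricting the outer factors to the complement of the Weierstrass points, we see that this composition is
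$$\pm2\,Z\bigl(d\log(x-e_i)\wedge d\log(x-e_{i'})\bigr).$$
It is decomposable, because $L^2_1=0$. Hence $\Lambda\xi_S=0$ in $\CHb$, and so
$$\Lambda(\theta^{j+1}\xi_S)=(j+1)(g-2n-j)\,\theta^{j}\xi_S .$$
Since $\theta^{g+1}=0$, descending induction on $j$ gives $\theta^j\xi_S=0$ whenever $j+2n>g$.
\end{proof}

The forms used in the proof are nonzero in $L^n_m$ for all $n\le m$, while their cycles vanish in $\CHb$ as soon as $m+n>g$. So the bound for the second map in Th.~\ref{fibre} is sharp.

\section{Final Remarks}

\subsection{The fundamental group}
Consider an admissible variation of mixed Hodge structure on $B$ which is an extension of $\Q$ by $V^{\otimes k}(j)$, with $k<g$ and $k<2j$. It is determined by its class in $H^1(B,V^{\otimes k}(j))$ up to a constant extension (cf.~\cite{Ha}), and this class is a Hodge class. By Th.~\ref{family} the class vanishes unless $k=2m$ and $j=m+1$. In that case the extension is the regulator of some $Z(\eta)$, up to a constant.

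This applies to the augmentation ideal $J$ in the group ring of $\pi_1(C-\{q\},p)$, where $p$ and $q$ are Weierstrass points. One eigenspace of the involution on $J^l/J^{l+3}$ is an extension of $H_1(C)^{\otimes l}$ by $H_1(C)^{\otimes(l+2)}$. So it is such a regulator when $g>2l+2$. Colombo's theorem \cite{Co} is an exact formula, valid in every genus, for one component of the case $l=1$. By Th.~\ref{family} the monodromy classes of the products of these extensions, in the stable range, also come from the cycles $Z(\eta)$.

\subsection{What is not proved}
Th.~\ref{family} is a stable statement, and we do not prove Beilinson's Hodge conjecture for $\cC^k$ in degrees above $g$. In terms of $H^n(B,V^{\otimes k})$ our range is $n+k\le g$. Unlike the range obtained for the full braid group in \cite{MPPR}, it depends on the coefficients. Finally, Th.~\ref{fibre} and Th.~\ref{jac} describe the cycles constructed here. They do not say that a very general fibre carries no others.

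\end{document}
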